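\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sh}{Sh}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\Af}{\AA_{\mathrm f}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
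\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tG}{\widetilde{G}}

\title{The Hodge conjecture in low degree for compact quotients of the Lie ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex manifold whose universal cover is the type IV domain of dimension $n$. We show that every cohomology class on $X$ of degree less than $n/2$ becomes a polynomial in divisor classes on a finite \'etale cover. In particular, the Hodge conjecture holds for $X$ in codimension less than $n/4$. For congruence quotients defined by skew-hermitian forms over a quaternion division algebra, which have no special divisors, we prove the Hodge conjecture in codimension less than $(n+1)/3$. Bergeron, Millson and M\oe glin proved this for congruence quotients defined by quadratic forms.
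\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $D$ be the Lie ball of dimension $n$, the Hermitian symmetric space of $\SO(n,2)$. A compact quotient $X=\Gamma\backslash D$ by a torsion-free lattice is a smooth projective variety. Suppose that $\Gamma$ is a congruence subgroup of the special orthogonal group of a quadratic form. Then Bergeron, Millson and M\oe glin \cite{BMM17} proved the Hodge conjecture for $X$ in codimension $r<(n+1)/3$, by showing that the special cycles and the K\"ahler class account for all of $H^{r,r}(X)$.

Two kinds of lattice lie outside this setting.
\begin{itemize}
\item For even $n$, there are the lattices defined by skew-hermitian forms over a quaternion division algebra. Their special cycles all have even codimension, although there are many Hodge classes in odd codimension too (see \cite{Li92}). This case is set aside at the end of the introduction of \cite{BMM17}.
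\item For either kind of form, a lattice need not contain a congruence subgroup of the special orthogonal group, since that group is not simply connected. Its cohomology can then involve automorphic representations of $\GSpin$ whose central character is not a square. Arthur's classification \cite{Art13} does not cover these.
\end{itemize}
In this paper we treat both. The cycles we use are intersections of divisors on finite covers, and the divisors are supplied by the Lefschetz $(1,1)$ theorem.

\subsection{Main results}

Our first result makes no assumption on the lattice.

\begin{introtheorem}\label{thmA}
Let $X$ be a compact complex manifold whose universal cover is the Lie ball of dimension $n\ge3$. There is a finite \'etale cover $X'\to X$ such that, for every $j<n/2$, the image of $H^j(X,\QQ)$ lies in the subalgebra of $H^*(X',\QQ)$ generated by divisor classes. Hence the Hodge conjecture holds for $X$ in codimensions $r$ and $n-r$, for all $r<n/4$.
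\end{introtheorem}

For congruence subgroups we obtain the same range in the quaternionic case as is known in the quadratic case. Let $F$ be a totally real field, and $B$ a quaternion division algebra over $F$ which is split at all real places. Let $G$ be the identity component of the isometry group of an anisotropic skew-hermitian form over $B$. Suppose that $G$ is $\SO(n,e)$ at one real place, where $n\ge5$, and is compact at the others. Let $X$ be the quotient of the symmetric space by a torsion-free congruence subgroup of $G(F)$.

\begin{introtheorem}\label{thmB}
Suppose that $e=2$ and $r<(n+1)/3$. On a congruence cover of $X$, every class in $H^{r,r}(X)$ becomes a linear combination of products of $r$ divisor classes. Hence the Hodge conjecture holds for $X$ in codimensions $r$ and $n-r$.
\end{introtheorem}

The Tate conjecture over number fields follows in the same codimensions, in both theorems (Corollary \ref{cor:tate}). The method also applies to real hyperbolic manifolds of quaternionic type, which contain no closed totally geodesic hypersurfaces.

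\begin{introtheorem}\label{thmC}
Suppose that $e=1$ and $r<n/3$. On a congruence cover of $X$, every class in $H^r(X,\QQ)$ becomes a linear combination of cup products of $r$ classes of degree one.
\end{introtheorem}

As in \cite{BMM17}, we show that the relevant automorphic representations are theta lifts, by finding a pole of a standard $L$-function. It is suggested there that theta lifting should work in the quaternionic case as well, given a suitable criterion in terms of poles; we take this criterion from Yamana \cite{Yam13,Yam14}. It gives a non-zero theta integral for unspecified test data. A local multiplicity-one argument then lets us take the archimedean test vector to be the Kudla--Millson form, and the resulting theta series is a product of $r$ closed forms of degree $e$. Cup products of theta classes and the Lefschetz $(1,1)$ theorem were used together for ball quotients in \cite{BMM16}.

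We find the pole in two ways. For Theorem \ref{thmA} we use no trace formula. The Eichler--Shimura relation, proved for Shimura varieties of abelian type by Daniels--van Hoften--Kim--Zhang \cite{DvHKZ26}, shows in the usual way that one Satake parameter is far from the unit circle. The classification of unramified unitary representations then forces Frobenius to have a single eigenvalue. This gives a square root of the central character, and Landau's theorem gives the pole.

For Theorems \ref{thmB} and \ref{thmC} we carry a condition at a real place through the stable trace formula, following \cite{BC13,BMM17}. We need Arthur's classification only for quasi-split groups. The remaining hypotheses in that classification, and in the stabilisation, are established in the preprints \cite{AGIKMS24,HD26}.

\begin{remark}
We prove nothing for $(n+1)/3\le r\le n/2$. For $n/4\le r<(n+1)/3$ we treat only congruence subgroups of $G(F)$. Trialitarian lattices, which exist for $n=6$, are not covered by Theorem \ref{thmB}.
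\end{remark}

\subsection{Notation and conventions}\label{sec:notation}

\begin{itemize}
\item $F$ is a totally real field, $\AA$ its ring of ad\`eles, and $v_0$ a real place. For a finite place $v$, we write $q_v$ for the order of the residue field.

\item $B$ is either $F$, or a quaternion division algebra over $F$ split at all real places. Accordingly $V$ is a non-degenerate quadratic space over $F$, or skew-hermitian space over $B$. Its isometry group $\mathrm O(V)$ is a form of $\mathrm O_N$, where $N=\dim_FV$, resp.\ $N=2\dim_BV$. We write $G$ for the identity component, and $[G]=G(F)\backslash G(\AA)$.

\item We assume that $G$ is anisotropic, that $G(F_{v_0})=\SO(n,e)$ with $n\ge5$ and $e\in\{1,2\}$, and that $G$ is compact at the other real places. So $N=n+e$.

\item $G_\infty^+$ is the identity component of $G(F\otimes\RR)$, and $D$ its symmetric space. We put $K^+=\SO(n)\times\SO(e)$. The complexified Lie algebra at $v_0$ is $\fg=\mathfrak k\oplus\fp$, with $\fp=\CC^n\otimes\CC^e$.

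\item For $K\subset G(\Af)$ open compact, $\Gamma_K=G(F)\cap G_\infty^+K$. A \emph{congruence subgroup} is a subgroup of $G(F)\cap G_\infty^+$ containing some $\Gamma_K$ with finite index. We only consider torsion-free ones. Cohomology has complex coefficients unless stated otherwise.

\item $\tG=\GSpin(V)=(\Spin(V)\times\mathbf G_m)/\mu_2$, a central extension of $G$ by $\mathbf G_m$. The character $\nu\colon\tG\to\mathbf G_m$ is trivial on $\Spin(V)$ and is $z\mapsto z^2$ on $\mathbf G_m$. Twisting by a Hecke character $\eta$ means twisting by $\eta\circ\nu$. If $\eta^2=1$, then $\eta\circ\nu$ descends to a function on $[G]$, which is trivial on $G_\infty^+$.

\item For an unramified representation $\pi_v$ of $G(F_v)$ or $\tG(F_v)$, we write $c(\pi_v)$ for the multiset of eigenvalues of its Satake parameter in the standard representation. It has at most $N$ elements, and twisting by $\eta$ multiplies it by $\eta(v)$. The partial standard $L$-function is $L^S(s,\pi)=\prod_{v\notin S}\prod_{\beta\in c(\pi_v)}(1-\beta q_v^{-s})^{-1}$.

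\item Until \S\ref{sec:proofs}, $r\ge1$ is an integer with $3r<N-1$, and
\[ a=\tfrac N2-r-1. \]
Thus $r<n/2$ and $a>0$.
\end{itemize}

\section{Local theory}

\subsection{Cohomological representations}

Let $u_1,\dots,u_r\in\CC^n$ be the first $r$ weight vectors of the standard representation of $\SO(n)$; they span an isotropic subspace. Let $y_1,\dots,y_e$ be the standard basis of $\CC^e$. We write $A_r$ for the Vogan--Zuckerman $(\fg,K^+)$-module $A_\fq$ with Levi subgroup $\mathrm U(1)^r\times\SO(n-2r,e)$. The nilradical of $\fq$ meets $\fp$ in the span of the $u_i\otimes y_l$.

For a torsion-free cocompact lattice $\Gamma$, let $H_{[r]}(\Gamma)\subseteq H^{re}(\Gamma\backslash D)$ be the contribution of $A_r$ to Matsushima's formula. We view its elements as harmonic forms, that is, as $K^+$-maps from $\bigwedge^{re}\fp$ to the $A_r$-isotypic functions on $\Gamma\backslash\SO(n,e)^0$.

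The following facts are special cases of the results of \cite{VZ84}; see also \cite{BMM17}.

\begin{proposition}[Vogan--Zuckerman]\label{prop:VZ} \
\begin{enumerate}
\item Every $\SO(n)$-type of $A_r$ has highest weight $(b_1,\dots,b_r,0,\dots,0)$, with all $b_i\ge e$.
\item Let $\mu$ be the type with all $b_i=e$, on which $\SO(e)$ acts trivially. Then $\mu$ is the only $K^+$-type common to $A_r$ and $\bigwedge^{re}\fp$, and it occurs once in each. Its highest weight vector in $\bigwedge^{re}\fp$ is $\xi=\bigwedge_{i,l}(u_i\otimes y_l)$.
\item If $e=1$, then $H^r(\Gamma\backslash D)=H_{[r]}(\Gamma)$.
\item If $e=2$, then $H_{[r]}(\Gamma)$ is the primitive part of $H^{r,r}(\Gamma\backslash D)$. Moreover, $H^{i,j}(\Gamma\backslash D)=0$ if $i\ne j$ and $i,j<n/2$. The latter holds for all $n\ge3$.
\end{enumerate}
\end{proposition}

We fix a highest weight vector $f_\mu\in A_r$ of type $\mu$.

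\subsection{An archimedean test vector}

The Fock model of the Weil representation of $\mathrm O(n,e)\times\Sp_{2k}(\RR)$ is a polynomial ring $\cP_k=\CC[z,w]$. Here $z=(z_1,\dots,z_k)$ with $z_j\in\CC^n$, and $w=(w_{lj})$ is an $e\times k$ matrix. Put $\fg'=\mathfrak{sp}_{2k}(\CC)$. We need three properties of this model (see \cite{How89} or \cite[\S7]{KM90}):
\begin{itemize}
\item $K^+$ acts by linear substitutions.
\item The element $u\otimes y_l\in\fp$ acts as multiplication by $c\sum_j(u,z_j)w_{lj}$, for a constant $c\neq0$, plus an operator which lowers the degree in $z$.
\item For each $i,j$, some element of $\fg'$ acts as multiplication by $(z_i,z_j)$ plus an operator in $w$ alone.
\end{itemize}
For $k=r$ we put $\Delta=\det\big((u_i,z_j)\big)_{1\le i,j\le r}$.

\begin{proposition}\label{prop:testvector}
Let $0\le k\le r$, and let $E$ be a $\fg'$-module. Let $\langle-,-\rangle\colon\cP_k\times A_r\to E$ be a non-zero sesquilinear pairing which is $(\fg,K^+)$-invariant and $\fg'$-equivariant. Then $k=r$, and $\langle\Delta^e,f_\mu\rangle\ne0$.
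\end{proposition}

\begin{proof}
Call $P\in\cP_k$ \emph{null} if $\langle P,-\rangle=0$. The null polynomials form a proper subspace, stable under $K^+$, $\fg$ and $\fg'$.

Recall from \cite{KV78} that $\CC[z]$ is generated by the space $\cH$ of pluriharmonic polynomials, as a module over the ring generated by the $(z_i,z_j)$. Since $k\le r<n/2$, the space $\cH$ is the direct sum, over partitions $b$ with at most $k$ parts, of the irreducible representations of $\SO(n)\times\GL_k$ of highest weight $(b,b)$. The summand for $b$ lies in degree $|b|$. By Proposition \ref{prop:VZ}(1), it follows that $k=r$, and that
\begin{equation}\label{eq:null}
\text{every polynomial of degree less than $re$ in $z$ is null.}
\end{equation}
The representation of $\GL_r$ of highest weight $(e,\dots,e)$ is one-dimensional. So $\mu$ has multiplicity one in $\cH$. This copy $\cH_\mu$ of $\mu$ has highest weight vector $\Delta^e$.

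We claim that $\Delta^ew_{lj}Q$ is null, for all $l,j$ and all $Q\in\CC[w]$. Let $C_{ij}$ be the cofactors of the matrix $\big((u_i,z_j)\big)$, and put $R_i=C_{ij}\Delta^{e-1}Q$. Cramer's rule gives
\[ \Delta^ew_{lj}Q=\sum_i\Big(\sum_h(u_i,z_h)w_{lh}\Big)R_i. \]
Each $R_i$ has degree $re-1$ in $z$, so it is null, and hence so is $(u_i\otimes y_l)\cdot R_i$. The latter differs from $c$ times the $i$-th summand by a polynomial which is null by \eqref{eq:null}. This proves the claim.

Suppose now that $\Delta^e$ is null. By the claim, all of $\cH_\mu\otimes\CC[w]$ is null. By induction on the degree in $z$, this space generates the $\mu$-isotypic part of $\cP_r|_{\SO(n)}$ as a $\fg'$-module. Hence $\langle\cP_r,f_\mu\rangle=0$. Since $f_\mu$ generates $A_r$, the pairing is zero, a contradiction.

So $\Delta^e$ is not null. It is a highest weight vector of type $\mu$, and $\mu$ occurs once in $A_r$. Therefore it pairs non-trivially with $f_\mu$.
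\end{proof}

\begin{remark}\label{rem:compact}
At a real place where $G$ is compact, the Fock space is $\CC[z]$ with $z_j\in\CC^N$. For $k<N$, its $\SO(N)$-invariants are the polynomials in the $(z_i,z_j)$. So they are generated under $\fg'$ by the vector $1$.
\end{remark}

\subsection{Unramified unitary representations}

Let $v$ be a finite place of odd residue characteristic, at which $G$ is the special orthogonal group of a unimodular quadratic lattice. Put $q=q_v$. For $\alpha\in\CC^\times$ and $d\ge0$, define the multiset
\[ \alpha[d]=\{\alpha q^{(d-1)/2-j}:0\le j<d\},\qquad [d]=1[d]. \]

\begin{proposition}\label{prop:MT}
Let $\sigma$ be an irreducible unramified unitary representation of $G(F_v)$. Then $c(\sigma)$ is a union of multisets of the following two kinds:
\begin{itemize}
\item \emph{strings} $\epsilon[d]$, with $\epsilon=\pm1$;
\item \emph{pairs} $\alpha[d]\sqcup\alpha^{-1}[d]$, with $|\alpha|=q^t$, where $0\le t<1$ and $t\ne\frac12$.
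\end{itemize}
\end{proposition}

\begin{proof}
For split odd orthogonal groups and for symplectic groups, this follows from the classification of Mui\'c and Tadi\'c \cite{MT11}. They show that an unramified unitary representation is induced from a negative representation and from characters $\chi|\det|^t$ of groups $\GL_d$. Here $\chi$ is unitary, $0<t<1$, and $t<\frac12$ unless $\chi^2=1$. The parameter of a negative representation is a union of strings and of pairs with $t=0$. The value $t=\frac12$ can be omitted, since
\[ \epsilon q^{1/2}[d]\sqcup\epsilon q^{-1/2}[d]=\epsilon[d+1]\sqcup\epsilon[d-1]. \]
This settles the case of odd $N$.

Let $N$ be even. Take the unramified constituent of the induction of $\sigma$ to the full orthogonal group, and form its theta lift to $\Sp_{2k}(F_v)$ for $k$ large. This lift is non-zero and unitary \cite{Li89}. It is unramified, with Satake eigenvalues $\pm\big(c(\sigma)\sqcup[2k+1-N]\big)$ \cite{Kud86}. Write this multiset as a union of strings and pairs. Its largest element has absolute value $q^{k-N/2}$, whereas the elements of a pair have absolute value less than $q^{(k+1)/2}$. So the largest element is the top of a string, which must be $\pm[2k+1-N]$. Removing this string gives the result.
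\end{proof}

\begin{corollary}\label{cor:onestring}
Suppose that $e=2$ and $4r<n$, so that $a=n/2-r>r$. Let $\sigma$ be as above, and suppose that $c(\sigma)$ has an element of absolute value $q^{-a}$. Then
\[ c(\sigma)=\epsilon[d]\sqcup c',\qquad \epsilon=\pm1,\quad d\ge2a+1, \]
where all elements of $c'$ have absolute value in $[q^{-r},q^r]$. In particular, $\epsilon q^{-a}$ is the only element of $c(\sigma)$ of absolute value $q^{-a}$.
\end{corollary}

\begin{proof}
Suppose the given element belongs to a pair. Since $2a\in\ZZ$, this pair has $t=0$, and so $d\ge2a+1$. Then $N\ge4a+2=2n-4r+2>n+2$, which is false.

So the element belongs to a string of length $d\ge2a+1$. The complement $c'$ has at most $N-2a-1=2r+1$ elements. The exponents of a string in $c'$ are therefore at most $r$, and those of a pair are less than $(r+1)/2\le r$.
\end{proof}

\section{Theta series and cup products}

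\subsection{Theta lifts}

If $B=F$, let $W_k$ be the symplectic space of dimension $2k$. Otherwise, let $W_k=B^k$ with the hermitian form $\sum x_j\bar x_j$. In both cases $W_k=W_1^{\oplus k}$. The isometry group $H_k$ of $W_k$ is a form of $\Sp_{2k}$ which is split at the real places.

Fix a non-trivial character of $\AA/F$, and let $\cS_k$ be the ad\`elic Weil representation attached to the symplectic space $V\otimes_BW_k$. It carries commuting actions of $\mathrm O(V)(\AA)$ and $H_k(\AA)$ \cite{Kud94}. When $N$ is odd, $H_k(\AA)$ and its subgroups are to be replaced by their metaplectic covers throughout. For $\phi\in\cS_k$, let $\theta_k(g,h;\phi)$ be the theta function. For an automorphic form $f$ on the compact space $[G]$, put
\[ \theta_k(\phi,f)(h)=\int_{[G]}\theta_k(g,h;\phi)\overline{f(g)}\,\mathrm dg. \]
This is a smooth function on $H_k(F)\backslash H_k(\AA)$. The decomposition $W_k=W_1^{\oplus k}$ gives
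\begin{equation}\label{eq:product}
\theta_k(g,1;\phi_1\otimes\dots\otimes\phi_k)=\prod_j\theta_1(g,1;\phi_j)\qquad(g\in G_\infty^+).
\end{equation}

We shall use the following consequence of the doubling method and the regularised Siegel--Weil formula.

\begin{theorem}[M\oe glin, Ginzburg--Jiang--Soudry, Yamana]\label{thm:pole}
Let $\pi$ be an irreducible space of automorphic forms on $[G]$, unramified outside $S$. Then $L^S(s,\pi)$ has a meromorphic continuation. Suppose that it has a pole at a real point $s_0>1$. Then $k=N/2-s_0$ is a non-negative integer, and $\theta_k(\phi,f)\ne0$ for some $\phi\in\cS_k$ and $f\in\pi$.
\end{theorem}

The method is due to Kudla and Rallis \cite{KR94}. For $B=F$ see \cite{Moe97,GJS09}. Both cases are treated in \cite[\S\S9--10]{Yam14}, the quaternionic Siegel--Weil formula being proved in \cite{Yam13}.

\begin{remark}
These references work with cuspidal representations of $\mathrm O(V)(\AA)$, and allow a twist by a character trivial on $G(\AA)$. To obtain the form above, take a non-zero $f\in\pi$ which is spherical outside $S$. Extend it to an automorphic form on $\mathrm O(V)(\AA)$, invariant under the standard compact subgroup $K^S$ outside $S$ and supported on $\mathrm O(V)(F)G(\AA)K^S$. The irreducible constituents of the representation it generates are cuspidal, since $G$ is anisotropic, and they all have partial $L$-function $L^S(s,\pi)$. A twisted theta integral of the extended form is a linear combination of integrals $\theta_k(\phi,f)$.
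\end{remark}

\subsection{The Kudla--Millson form}

Let $\omega_{\alpha l}$ be the standard basis of $\fp^*$, and $z_{\alpha j}$ the coordinates of $z_j$. Following \cite{KM90}, define
\[ \varphi_j=\bigwedge_{l=1}^e\Big(\sum_{\alpha=1}^nz_{\alpha j}\,\omega_{\alpha l}\Big),\qquad
\varphi=\varphi_1\wedge\dots\wedge\varphi_r\in\Hom_{K^+}\big(\textstyle\bigwedge^{re}\fp,\cP_r\big). \]
Each $\varphi_j$ is a $(\fg,K^+)$-cocycle with values in the $j$-th copy of $\cP_1$. Expanding the wedge product gives
\begin{equation}\label{eq:KMvalue}
\varphi(\xi)=\pm\Delta^e.
\end{equation}

Let $\phi_{\mathrm f}$ be a vector in the finite part of $\cS_r$. Take the test vector $\varphi$ at $v_0$, the vector $1$ at the other real places, and $\phi_{\mathrm f}$ at the finite places. Restricting the theta function to $G_\infty^+\times\{1\}$ gives a closed form $\Theta_r(\phi_{\mathrm f})$ of degree $re$ on $D$, invariant under a congruence subgroup. Now $\phi_{\mathrm f}$ is a finite sum of tensors $\phi_1\otimes\dots\otimes\phi_r$, and \eqref{eq:product} gives
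\begin{equation}\label{eq:wedge}
\Theta_r(\phi_1\otimes\dots\otimes\phi_r)=\Theta_1(\phi_1)\wedge\dots\wedge\Theta_1(\phi_r).
\end{equation}
So the class of $\Theta_r(\phi_{\mathrm f})$ is a sum of products of $r$ classes of degree $e$.

\subsection{From poles to cup products}

\begin{definition}
An automorphic representation $\pi$ of $G(\AA)$ has \emph{type $r$} if $\pi_{v_0}$ contains $A_r$ as a $(\fg,K^+)$-module, and $\pi_v$ is trivial at the other real places.

We say that $(\mathrm P_r)$ holds if, for every $\pi$ of type $r$, there are a Hecke character $\eta$ with $\eta^2=1$ and a finite set $S$ such that $L^S(s,\pi\otimes\eta)$ has a pole at a real point $s_0\ge a+1$.
\end{definition}

\begin{proposition}\label{prop:detect}
Assume $(\mathrm P_r)$. Let $\Gamma$ be a congruence subgroup, and $\omega\in H_{[r]}(\Gamma)$ a non-zero harmonic form. Then, on some congruence cover, $\omega$ has non-zero inner product with a form $\Theta_r(\phi_{\mathrm f})$.
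\end{proposition}

\begin{proof}
Let $\cA_r$ be the sum of the spaces of automorphic forms of type $r$. Consider the subspace of those $f\in\cA_r$ with $\theta_r(\phi,\eta f)=0$ for all $\phi$ and all quadratic $\eta$. It is a subrepresentation, and we claim that it is zero.

Otherwise it contains an irreducible $\pi$. By $(\mathrm P_r)$ and Theorem \ref{thm:pole}, some twist $\pi\otimes\eta$ has a non-zero theta lift to $H_k$, where $k=N/2-s_0\le r$. The Fock space is dense in the archimedean part of $\cS_k$, so this lift gives a non-zero pairing as in Proposition \ref{prop:testvector}. Hence $k=r$, contrary to the choice of $\pi$.

We may suppose that $\Gamma=\Gamma_K$. Regard $f=\omega(\xi)$ as a function on $\Gamma\backslash G_\infty^+$, and extend it by zero to $[G]/K$. Then $f$ is a non-zero element of $\cA_r$. It generates a copy of $A_r$ under $\fg$, in which it corresponds to $f_\mu$. By the claim, there are $\eta$ and $\phi$ with $\theta_r(\phi,\eta f)\ne0$. We may take $\phi$ to be a pure tensor whose archimedean components lie in the Fock spaces. By Remark \ref{rem:compact} and Proposition \ref{prop:testvector}, we may then take
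\[ \phi=\Delta^e\otimes1\otimes\phi_{\mathrm f}. \]

By real approximation, $H_r(F)H_r(\Af)$ is dense in $H_r(\AA)$. So $\theta_r(\phi,\eta f)$ is non-zero at some $h\in H_r(\Af)$. Replacing $\phi_{\mathrm f}$ by $h\phi_{\mathrm f}$, we obtain
\[ \int_{[G]}\theta_r(g,1;\phi)\,\eta(g)\,\overline{f(g)}\,\mathrm dg\ne0. \]

Choose an open normal subgroup $K'\subseteq K$ which fixes $\phi_{\mathrm f}$ and on which $\eta$ is trivial. The support of $f$ in $[G]/K'$ is contained in finitely many translates of $\Gamma_{K'}\backslash G_\infty^+$ by elements $\kappa\in K$, and $\eta$ is constant on each. So for some $\kappa$ we have
\[ \int_{\Gamma_{K'}\backslash G_\infty^+}\theta_r(g,1;\Delta^e\otimes1\otimes\kappa\phi_{\mathrm f})\,\overline{\omega(\xi)(g)}\,\mathrm dg\ne0. \]
The map $\omega$ factors through the unique copy of $\mu$ in $\bigwedge^{re}\fp$. By Schur's lemma and \eqref{eq:KMvalue}, this integral is therefore a non-zero multiple of the inner product of $\Theta_r(\kappa\phi_{\mathrm f})$ and $\omega$.
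\end{proof}

\begin{theorem}\label{thm:cup}
Assume $(\mathrm P_j)$ for $1\le j\le r$, and let $\Gamma$ be a congruence subgroup. Put $U^r=H^r(\Gamma\backslash D)$ if $e=1$, and $U^r=H^{r,r}(\Gamma\backslash D)$ if $e=2$. On some congruence cover, every class in $U^r$ becomes a linear combination of products of $r$ classes of degree $e$.
\end{theorem}

\begin{proof}
We work in the direct limit of the cohomology of the congruence covers, with the inner product normalised by the volume. Let $P$ be the span of the products of $r$ classes of degree $e$. If $e=2$, then $P$ consists of classes of type $(r,r)$, by Proposition \ref{prop:VZ}(4) and the assumption $n\ge5$.

The orthogonal projection onto the cohomology of $\Gamma\backslash D$ is given by averaging over finite quotients of $\Gamma$, so it maps $P$ into $P\cap U^r$. Hence a class $\omega\in U^r$ orthogonal to $P\cap U^r$ is orthogonal to $P$.

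Such an $\omega$ lies in $H_{[r]}(\Gamma)$. For $e=1$ this is Proposition \ref{prop:VZ}(3). For $e=2$, induction on $r$ shows that $P$ contains the product of $U^{r-1}$ with the K\"ahler class, so $\omega$ is primitive. Now \eqref{eq:wedge} and Proposition \ref{prop:detect} give $\omega=0$. Thus $U^r\subseteq P$. One cover suffices because $U^r$ is finite-dimensional.
\end{proof}

\section{Poles from the congruence relation}

In this section $e=2$ and $4r<n$. We fix an odd prime $\ell$ and an isomorphism $\overline\QQ_\ell\cong\CC$.

\subsection{Shimura varieties}

Give $\operatorname{Res}_{F/\QQ}\tG$ the Shimura datum which is the usual one for $\GSpin(n,2)$ at $v_0$, and is trivial at the other real places. It has reflex field $F$. It is of abelian type, being of type $B$ or $D^{\RR}$ in the classification of \cite[\S2.3]{Del79}. The Shimura varieties $\Sh_K$ are smooth and projective of dimension $n$, for $K$ small. Their neutral components are cofinal among the quotients of $D$ by congruence subgroups of $\Spin(V)(F)$ \cite[\S2.1]{Del79}.

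Let $\Pi$ be an automorphic representation of $\tG(\AA)$ which contributes to $H^{2r}(\Sh_K)$. Let $\chi$ be the character by which the central subgroup $\AA^\times$ acts. It is trivial at infinity, so it has finite order, and $\Pi$ is unitary. Put
\[ M=\Hom_{\tG(\Af)}\Big(\Pi_{\mathrm f},\varinjlim_KH^{2r}_{\text{\'et}}(\Sh_{K,\overline F},\overline\QQ_\ell)\Big). \]
This is a non-zero finite-dimensional representation of $\Gal(\overline F/F)$.

The representation of the dual group attached to our Shimura datum is the standard one. So the Eichler--Shimura relation, conjectured in \cite[\S6]{BR94} and proved for abelian type in \cite{DvHKZ26}, has the following consequence.

\begin{theorem}[Daniels--van Hoften--Kim--Zhang]\label{thm:ES}
For almost all $v$, every eigenvalue of geometric Frobenius at $v$ on $M$ belongs to $q_v^{n/2}c(\Pi_v)$.
\end{theorem}

With the opposite sign conventions, $\Pi_v$ is replaced by its contragredient. This only inverts the character $\eta$ constructed below.

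\subsection{A square root of the central character}

\begin{proposition}\label{prop:square}
There is a Hecke character $\eta$ of finite order with $\eta^2=\chi$, such that the automorphic representation $\pi=\Pi\otimes\eta^{-1}$ of $G(\AA)$ satisfies $q_v^{-a}\in c(\pi_v)$ for almost all $v$.
\end{proposition}

\begin{proof}
Let $v$ lie outside a sufficiently large finite set, and let $\alpha$ be an eigenvalue of Frobenius on the Tate twist $M(r)$. By Deligne's purity theorem, $|\alpha|=1$. By Theorem \ref{thm:ES}, we have $\alpha q_v^{-a}\in c(\Pi_v)$.

Choose an unramified square root of $\chi_v$. The twist of $\Pi_v$ by its inverse is an unramified unitary representation of $G(F_v)$, to which Corollary \ref{cor:onestring} applies. We conclude that Frobenius has only one eigenvalue $\alpha_v$ on $M(r)$, and that $\alpha_v^2=\chi(v)$.

Let $M_0$ be an irreducible constituent of $M(r)$. By Chebotarev's theorem, every element of $\Gal(\overline F/F)$ has only one eigenvalue on $M_0$. So the semisimple representation $M_0\otimes M_0^\vee$ is unipotent, and hence trivial by Kolchin's theorem. Thus $M_0$ is a character. Its square is $\chi$, so it has finite order, and it corresponds to a Hecke character $\eta$ with $\eta(v)=\alpha_v$.

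The twist $\Pi\otimes\eta^{-1}$ is trivial on $\AA^\times$, so by Hilbert's Theorem 90 it consists of functions on $[G]$. Its Satake eigenvalues at $v$ include $q_v^{-a}$.
\end{proof}

\begin{corollary}\label{cor:descent}
A harmonic $2r$-form on $D$ which is invariant under a congruence subgroup of $\Spin(V)(F)$ is invariant under a congruence subgroup of $G(F)$.
\end{corollary}

\begin{proof}
Such a form is the restriction to the neutral component of a harmonic form on some $\Sh_K$. The latter is a finite sum of forms belonging to representations $\Pi$ as above. Multiplying one of these by $\eta^{-1}\circ\nu$ does not change its restriction to $D$, and turns it into a form coming from $[G]$.
\end{proof}

\subsection{The pole}

\begin{theorem}\label{thm:P1}
If $e=2$ and $4r<n$, then $(\mathrm P_r)$ holds.
\end{theorem}

\begin{proof}
Let $\pi$ have type $r$. Its pullback to $\tG(\AA)$ contributes to $H^{2r}(\Sh_K)$ and has $\chi=1$. By Proposition \ref{prop:square}, after a quadratic twist we have $q_v^{-a}\in c(\pi_v)$ for all $v$ outside a finite set $S$. Enlarging $S$, Corollary \ref{cor:onestring} gives $c(\pi_v)=[d_v]\sqcup c'_v$ with $d_v\ge2a+1$. Factor $L^S(s,\pi)=L_1(s)L_2(s)$ accordingly.

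The Euler product $L_2$, formed from the $c'_v$, is holomorphic and non-zero for $\operatorname{Re}s>r+1$. So $L_1$ continues meromorphically to this half-plane. On the other hand, $L_1$ is a Dirichlet series with non-negative coefficients. Its abscissa of convergence $s_0$ is finite, because $d_v\le N$. It is at least $a+1$, because $\sum_vq_v^{-1}$ diverges.

By Landau's theorem, $L_1$ is singular at $s_0$. Since $s_0\ge a+1>r+1$, this singularity is a pole, and it is also a pole of $L^S(s,\pi)$.
\end{proof}

\section{Poles from the trace formula}

In this section $N=2m$ is even, and $e\in\{1,2\}$. Thus $a=m-r-1$ is a positive integer.

Let $\cG$ be the class of products of quasi-split even special orthogonal groups over $F$, whose standard representations have total dimension $N$, with no factor a split $\SO_2$. The elliptic endoscopic groups of $G$, and those of any member of $\cG$, belong to $\cG$. The $L$-embeddings are compatible with the standard representations \cite[\S1.2]{Art13}.

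At the real places, we consider only representations whose infinitesimal character has eigenvalues
\[ \Lambda=\{\pm(m-1),\dots,\pm1,0,0\} \]
in the standard representation. This includes the components of any $\pi$ of type $r$. Such an infinitesimal character is regular and integral for each of our groups.

\subsection{Small parameters}

\begin{definition}
Let $G'\in\cG\cup\{G\}$. An $L$-parameter for $G'(F_{v_0})$ is \emph{small} if, in the standard representation, its restriction to $\CC^\times$ contains no character $z^i\bar z^j$ with $i\ge a$ and $j\ge a$. A virtual character is \emph{small} if it is a linear combination of irreducible characters with small parameters.
\end{definition}

\begin{lemma}\label{lem:transfer}
The endoscopic transfer of a small stable virtual character is small.
\end{lemma}

\begin{proof}
We first show that the standard characters with small parameters span the space of small virtual characters. We use the geometric parameters of \cite[Chapters 5--6]{ABV92}. An $L$-parameter corresponds to an orbit of pairs, consisting of an element $y$ of the $L$-group and the canonical flat through a semisimple element $\lambda$. For a suitable $\lambda$ in the flat, its restriction to $\CC^\times$ is $z^\lambda\bar z^{\operatorname{Ad}(y)\lambda}$.

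Let $E\subset\CC^N$ be the sum of the eigenspaces of $\lambda$ with eigenvalue at least $a$. It depends only on the flat. The parameter is small if and only if $E\cap yE=0$, which is an open condition. By \cite[Corollary 1.25]{ABV92}, the orbit of a standard module lies in the closure of the orbit of each of its composition factors. So a standard module with small parameter has only small composition factors. The multiplicity matrix is unitriangular, and the assertion follows.

A stable virtual character is a linear combination of the stable sums of standard characters attached to $L$-parameters \cite[Chapter 18]{ABV92}. If it is small, then only small parameters occur, by the above. The transfer of such a stable sum is a combination of standard characters attached to the image parameter; see \cite{She82} and \cite[Chapter 26]{ABV92}. The image of a small parameter is small.
\end{proof}

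\begin{lemma}\label{lem:Aq} \
\begin{enumerate}
\item If $\pi$ has type $r$, then $\pi_{v_0}$ is not small.
\item Let $A_\fq(\lambda)$ be a cohomological representation of $G'(F_{v_0})$, whose Levi subgroup $L$ is a product of unitary groups and at most one form of $\SO_{2m_0}$. Suppose the latter carries the entries $(m_0-1,\dots,0)$ of the infinitesimal character, and put $m_0=0$ if it is absent. If $m_0\le a$, then $A_\fq(\lambda)$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 6.16]{VZ84}, the Langlands data of $A_\fq(\lambda)$ live on a maximally split Cartan subgroup of $L$. The restriction of the parameter to $\CC^\times$ is $z^\gamma\bar z^{-\vartheta\gamma}$. Here $\vartheta$ is the Cartan involution, and $\gamma=\lambda+\rho$ is formed using $\fq$ and an Iwasawa positive system for $L$.

In case (1), the entry $m-r-1=a$ of $\gamma$ lies on a split coordinate of $\SO(n-2r,e)$. So the parameter contains $z^a\bar z^a$.

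In case (2), we may choose coordinates in which the entries of $\gamma$ are non-negative and $\vartheta$ permutes the coordinates of each unitary factor. These factors therefore contribute characters $z^i\bar z^j$ with $ij\le0$. The orthogonal factor contributes characters with $|i|\le m_0-1<a$.
\end{proof}

\subsection{Passage to a quasi-split group}

\begin{proposition}\label{prop:quasisplit}
Let $\pi$ have type $r$. There are $G'\in\cG$ and a discrete automorphic representation $\pi'$ of $G'(\AA)$, with infinitesimal characters $\Lambda$, such that $c(\pi'_v)=c(\pi_v)$ for almost all $v$ and $\pi'_{v_0}$ is not small.
\end{proposition}

\begin{proof}
For $G'\in\cG\cup\{G\}$, let $I^{G'}$ be the part of the discrete trace formula with infinitesimal characters $\Lambda$, and with Satake eigenvalues $c(\pi_v)$ at almost all places. The infinitesimal character is regular, so proper Levi subgroups do not contribute. Hence $I^{G'}$ is the trace on the corresponding part of the discrete spectrum. The stabilisation of the trace formula \cite[\S\S3.2--3.3]{Art13}, \cite[Chapitre X]{MW16} gives
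\begin{equation}\label{eq:STF}
I^{G'}(f)=\sum_{G''}\iota(G',G'')\,S^{G''}(f^{G''}),
\end{equation}
where the sum is over elliptic endoscopic data, and the distributions $S^{G''}$ are stable. If $G'$ is quasi-split, the term $G''=G'$ is $S^{G'}(f)$, and the other groups $G''$ have smaller dimension.

Call one of these distributions small if, for each fixed test function away from $v_0$, it is a small virtual character at $v_0$. Suppose the proposition is false. Then $I^{G'}$ is small for all $G'\in\cG$. By \eqref{eq:STF}, Lemma \ref{lem:transfer} and induction on the dimension, $S^{G'}$ is small for all $G'\in\cG$. Applying \eqref{eq:STF} to $G$, we find that $I^G$ is small.

Now take the test function away from $v_0$ to be the idempotent of a compact open subgroup which fixes a non-zero vector of $\pi$. Then $I^G$ becomes a sum of irreducible characters with non-negative coefficients, in which $\pi_{v_0}$ occurs. This contradicts Lemma \ref{lem:Aq}(1).
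\end{proof}

\subsection{The Arthur parameter}

\begin{theorem}\label{thm:P2}
If $N$ is even and $3r<N-1$, then $(\mathrm P_r)$ holds.
\end{theorem}

\begin{proof}
Let $\pi$ have type $r$, and take $\pi'$ as in Proposition \ref{prop:quasisplit}. Apply \cite[Theorem 1.5.2]{Art13} to each factor of $G'$. We obtain a formal sum $\psi=\boxplus_h\,\tau_h\boxtimes S_{d_h}$, where $\tau_h$ is a self-dual unitary cuspidal representation of $\GL_{n_h}(\AA)$, $S_d$ is the $d$-dimensional representation of $\mathrm{SL}_2$, and $\sum n_hd_h=N$. For every quadratic $\eta$ and sufficiently large $S$,
\begin{equation}\label{eq:Lfactor}
L^S(s,\pi\otimes\eta)=\prod_h\prod_{j=0}^{d_h-1}L^S\big(s-\tfrac{d_h-1}2+j,\tau_h\otimes\eta\big).
\end{equation}
Moreover, up to outer automorphisms, $\pi'_{v_0}$ lies in the packet of $\psi_{v_0}$. In particular, $\psi_{v_0}$ has infinitesimal character $\Lambda$.

Let $z^i\bar z^j$ occur in the parameter of $\tau_{h,v_0}$. Then $i,j\in\frac{d_h-1}2+\ZZ$, so $i+j\in\ZZ$. The bound of Jacquet and Shalika gives $|i+j|<1$, and hence $j=-i$. So $\psi_{v_0}$ is a sum of terms of two kinds:
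\begin{itemize}
\item $\delta\boxtimes S_d$, with $\delta$ a two-dimensional discrete series parameter;
\item $\epsilon\boxtimes S_d$, with $\epsilon$ a quadratic character and $d$ odd.
\end{itemize}
Each term of the second kind contributes a zero to $\Lambda$, and also a $1$ if $d>1$. So either there are no such terms, or there are two, of the form $\epsilon\boxtimes S_{d_0}$ and $\epsilon'\boxtimes S_1$. In the latter case they belong to the same factor of $G'$, by parity.

The infinitesimal character is regular and integral, so $\psi_{v_0}$ is an Adams--Johnson parameter \cite{AJ87}. By \cite{AMR18}, its packet consists of representations $A_\fq(\lambda)$ as in Lemma \ref{lem:Aq}(2). There is one unitary factor for each term of the first kind, and $2m_0=d_0+1$ if terms of the second kind are present. Since $\pi'_{v_0}$ is not small, they are present, and $m_0\ge a+1$. Thus
\[ d_0\ge2a+1=N-2r-1\ge3. \]
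Since $3r\le N-2$, this gives $3d_0>N$.

Let $\tau\boxtimes S_{d_0}$ be the summand of $\psi$ which gives rise to $\epsilon\boxtimes S_{d_0}$. As $3d_0>N$, the rank of $\tau$ is at most $2$. If it were $2$, then $\tau_{v_0}$ would be a sum of two characters, and $\psi_{v_0}$ would have two terms of the second kind with $d>1$. So $\tau$ is a quadratic character $\eta$.

Any other summand with $d_h\ge d_0$ would satisfy $n_hd_h\le N-d_0<2d_0$, and so have $n_h=1$. This would again give two terms of the second kind with $d>1$. Hence all the other summands have $d_h<d_0$.

Now evaluate \eqref{eq:Lfactor} at $s_0=(d_0+1)/2\ge a+1$. One factor is the partial Dedekind zeta function at $1$. Every other factor is evaluated at a point $\ge\frac32$, where its Euler product converges absolutely. So $L^S(s,\pi\otimes\eta)$ has a pole at $s_0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

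\subsection{Algebraic cycles}

\begin{lemma}\label{lem:hodge}
Let $\varpi\colon X'\to X$ be a finite \'etale cover of smooth projective complex varieties of dimension $n$. Suppose that $\varpi^*H^{r,r}(X)$ lies in the complex span of the products of $r$ divisor classes. Then $H^{r,r}(X)$ and $H^{n-r,n-r}(X)$ are spanned by classes of algebraic cycles. In particular, the Hodge conjecture holds in codimensions $r$ and $n-r$.
\end{lemma}

\begin{proof}
Since $\varpi_*\varpi^*$ is multiplication by the degree, $H^{r,r}(X)$ is spanned by pushforwards of intersections of divisors. The hard Lefschetz theorem gives the statement for $n-r$. Finally, a rational class in the complex span of some rational classes lies in their rational span.
\end{proof}

If $e=2$ and $n\ge5$, then $H^{2,0}(\Gamma\backslash D)=0$ by Proposition \ref{prop:VZ}(4). So, by the Lefschetz $(1,1)$ theorem, $H^2(\Gamma\backslash D)$ is spanned by divisor classes.

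\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmC}]
Here $N$ is even, and the hypothesis on $r$ is $3r<N-1$. Passing to a congruence cover, we may suppose that the lattice lies in $G_\infty^+$. By Theorem \ref{thm:P2}, the condition $(\mathrm P_j)$ holds for $1\le j\le r$. Theorem \ref{thm:cup} then gives Theorem \ref{thmC}, the passage to rational coefficients being as in Lemma \ref{lem:hodge}. Together with that lemma, it also gives Theorem \ref{thmB}.
\end{proof}

\subsection{Arbitrary lattices}

\begin{proof}[Proof of Theorem \ref{thmA}]
We are free to replace $X$ by a finite \'etale cover. So write $X=\Gamma\backslash D$, with $\Gamma$ a torsion-free cocompact lattice in the identity component of $\operatorname{Aut}(D)$. By Proposition \ref{prop:VZ}(4), the cohomology in degree $j<n/2$ vanishes for odd $j$, and has type $(r,r)$ for $j=2r$. If $n\le8$, then $r\le1$, and the Lefschetz $(1,1)$ theorem gives the result. Suppose that $n\ge9$.

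By Margulis' theorem \cite[Chapter IX]{Mar91}, $\Gamma$ is commensurable with the image of an arithmetic subgroup of an absolutely almost simple, simply connected group over a totally real field $F$. This group is $\Spin(n,2)$ at one real place, is compact at the others, and is anisotropic because $X$ is compact. Its type is $B_l$ with $l\ge5$, or $D_l$ with $l\ge6$. By the classification of classical groups over number fields, it is $\Spin(V)$ for some $V$ as in \S\ref{sec:notation}. The quaternion algebra, if there is one, is split at the real places because no real factor has type $\SO^*$.

The group $\Spin(V)$ has real rank $2$, and it has the congruence subgroup property. Indeed, for these types the congruence kernel is central, by theorems of Kneser, Rapinchuk and Tomanov, and it is dual to the metaplectic kernel \cite[Theorems 9.5, 9.15 and 9.24]{PlR94}. The metaplectic kernel is trivial by the main theorem of \cite{PrR96}, since the real Lie group $\Spin(n,2)$ is not simply connected.

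So, after passing to a cover, $X$ is the quotient of $D$ by a congruence subgroup of $\Spin(V)(F)$. By Corollary \ref{cor:descent}, the harmonic forms on $X$ of degree less than $n/2$ are all invariant under one congruence subgroup of $G(F)$. By Theorems \ref{thm:P1} and \ref{thm:cup}, their classes become polynomials in divisor classes on $\Gamma_1\backslash D$, for a smaller congruence subgroup $\Gamma_1$. The lattices $\Gamma$ and $\Gamma_1$ are commensurable, and we take $X'$ to be a common finite cover of the two quotients. The last assertion follows from Lemma \ref{lem:hodge}.
\end{proof}

\subsection{The Tate conjecture}

\begin{corollary}\label{cor:tate}
Let $X$ and $r$ be as in Theorem \ref{thmA} or Theorem \ref{thmB}, and let $X_0$ be a model of $X$ over a number field $k\subset\CC$. For every prime $\ell$ and for $j\in\{r,n-r\}$, the Galois invariants in $H^{2j}_{\textup{\'et}}(X_{0,\bar k},\QQ_\ell(j))$ are spanned by classes of algebraic cycles.
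\end{corollary}

\begin{proof}
Let $C$ be the span of the cycle classes over $\bar k$. By Lemma \ref{lem:hodge}, it has dimension $h^{j,j}(X)$, and the Galois group acts on it through a finite quotient. By the Hodge--Tate comparison theorem \cite{Fal88} at a place above $\ell$, the Hodge--Tate weight $0$ occurs in $H^{2j}_{\text{\'et}}(X_{0,\bar k},\QQ_\ell(j))$ with multiplicity exactly $h^{j,j}(X)$. So it does not occur in the quotient by $C$, and this quotient has no non-zero invariants.
\end{proof}

\begin{thebibliography}{DvHKZ26}

\bibitem[ABV92]{ABV92} J.~Adams, D.~Barbasch and D.~Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, Birkh\"auser, 1992.

\bibitem[AJ87]{AJ87} J.~Adams and J.~Johnson, \emph{Endoscopic groups and packets of non-tempered representations}, Compos. Math. \textbf{64} (1987), 271--309.

\bibitem[AMR18]{AMR18} N.~Arancibia, C.~M\oe glin and D.~Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. \textbf{27} (2018), 1023--1105.

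\bibitem[Art13]{Art13} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Colloq. Publ. 61, Amer. Math. Soc., 2013.

\bibitem[AGI+24]{AGIKMS24} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, preprint, arXiv:2410.13504.

\bibitem[BC13]{BC13} N.~Bergeron and L.~Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math. \textbf{192} (2013), 505--532.

\bibitem[BMM16]{BMM16} N.~Bergeron, J.~Millson and C.~M\oe glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. \textbf{216} (2016), 1--125.

\bibitem[BMM17]{BMM17} N.~Bergeron, J.~Millson and C.~M\oe glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017), 4495--4624; arXiv:1110.3049.

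\bibitem[BR94]{BR94} D.~Blasius and J.~Rogawski, \emph{Zeta functions of Shimura varieties}, Motives, Proc. Sympos. Pure Math. 55, Part 2, Amer. Math. Soc., 1994, pp.~525--571.

\bibitem[DvHKZ26]{DvHKZ26} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, preprint, arXiv:2603.24921.

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, Amer. Math. Soc., 1979, pp.~247--289.

\bibitem[Fal88]{Fal88} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988), 255--299.

\bibitem[GJS09]{GJS09} D.~Ginzburg, D.~Jiang and D.~Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu \textbf{8} (2009), 693--741.

\bibitem[HD26]{HD26} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, preprint, arXiv:2611.26750.

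\bibitem[How89]{How89} R.~Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989), 535--552.

\bibitem[KV78]{KV78} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978), 1--47.

\bibitem[Kud86]{Kud86} S.~Kudla, \emph{On the local theta-correspondence}, Invent. Math. \textbf{83} (1986), 229--255.

\bibitem[Kud94]{Kud94} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994), 361--401.

\bibitem[KM90]{KM90} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.

\bibitem[KR94]{KR94} S.~Kudla and S.~Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. \textbf{140} (1994), 1--80.

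\bibitem[Li89]{Li89} J.-S.~Li, \emph{Singular unitary representations of classical groups}, Invent. Math. \textbf{97} (1989), 237--255.

\bibitem[Li92]{Li92} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. \textbf{428} (1992), 177--217.

\bibitem[Mar91]{Mar91} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[M\oe 97]{Moe97} C.~M\oe glin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory \textbf{7} (1997), 201--229.

\bibitem[MW16]{MW16} C.~M\oe glin and J.-L.~Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, Birkh\"auser, 2016.

\bibitem[MT11]{MT11} G.~Mui\'c and M.~Tadi\'c, \emph{Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations}, On certain $L$-functions, Clay Math. Proc. 13, Amer. Math. Soc., 2011, pp.~375--438.

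\bibitem[PlR94]{PlR94} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PrR96]{PrR96} G.~Prasad and A.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

\bibitem[She82]{She82} D.~Shelstad, \emph{$L$-indistinguishability for real groups}, Math. Ann. \textbf{259} (1982), 385--430.

\bibitem[VZ84]{VZ84} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. \textbf{53} (1984), 51--90.

\bibitem[Yam13]{Yam13} S.~Yamana, \emph{On the Siegel--Weil formula for quaternionic unitary groups}, Amer. J. Math. \textbf{135} (2013), 1383--1432.

\bibitem[Yam14]{Yam14} S.~Yamana, \emph{$L$-functions and theta correspondence for classical groups}, Invent. Math. \textbf{196} (2014), 651--732.

\end{thebibliography}

\end{document}
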